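\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\def\ddc{dd^c}
\def\F{\mathcal F}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cK{\mathcal K}
\def\cG{\mathcal G}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\e{\epsilon}
\def\tm{\tilde m}

\title{Approximation of singular K\"ahler-Einstein metrics by smooth manifolds with the sharp Ricci lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $(X,B)$ be a projective klt pair of complex dimension $n$, and let $\omega$ be a K\"ahler-Einstein metric on it \cite{EGZ,BBEGZ}, so that $\Ric(\omega)=\lambda\omega+2\pi[B]$. Write $\hat X$ for the metric completion of the locus where $\omega$ is smooth. Chen, Donaldson and Sun \cite{CDS}, and Tian \cite{Tian}, treated the case of a Fano manifold with a cone angle along a smooth pluri-anticanonical divisor. They showed that $\hat X$ is then a Gromov-Hausdorff limit of smooth K\"ahler metrics on $X$ with $\Ric\geq\lambda$. Here we approximate $\hat X$ by smooth manifolds for every pair, in every dimension and for every sign of $\lambda$. We use only the inequality $\Ric(\omega)\geq\lambda\omega$, in the sense of Definition \ref{def} below.

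\begin{theo}\label{thm1}
Let $\omega$ be a singular K\"ahler metric with $\Ric\geq\lambda$, for example a K\"ahler-Einstein metric on a projective klt pair. There are a resolution $Y\to X$, which is an isomorphism over a dense Zariski open set $U$ where $\omega$ is smooth, and smooth Riemannian metrics $G_i$ on $Y\times S^2$ such that
\begin{enumerate}
\item $\Ric(G_i)\geq(\lambda-1/i)G_i$;
\item over compact sets $K_i$ exhausting $U$, $G_i$ is the product of $\omega$ with a round sphere of radius $\rho_i\to0$;
\item with normalized volume measures, $(Y\times S^2,G_i)$ converges to $\hat X$ in the measured Gromov-Hausdorff sense.
\end{enumerate}
\end{theo}

If $\lambda\neq0$, scaling by constants tending to $1$ gives $\Ric\geq\lambda$ exactly. The result also holds for log canonical pairs with $K_X+B$ ample, where cone angle zero is allowed: see Theorem \ref{thmlc}. It rests on a statement about K\"ahler metrics on $Y$ itself.

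\begin{theo}\label{thm2}
For $\omega$ as in Theorem \ref{thm1} there are $Y$, $U$ as above and K\"ahler metrics $\omega_i$ on $Y$ with $[\omega_i]\to[\omega]$ and $\omega_i\to\omega$ in $C^\infty_{loc}(U)$, such that the least eigenvalue $k_i$ of $\Ric(\omega_i)$ satisfies
\[
\int_Y(\lambda-k_i)_+\,h^2\,\omega_i^n\leq\frac1i\int_Y(|\nabla h|^2+h^2)\,\omega_i^n\qquad\text{for all }h\in C^\infty(Y).
\]
\end{theo}

The resolution is of a special kind. Write $A_X$ for log discrepancy. We call a projective birational morphism $X'\to X$ of $\mathbb Q$-factorial klt varieties a \emph{step} if there are an ideal $\fb$ and $c>0$ such that $(X,\fb^c)$ is klt and $A_X(E)-c\ord_E\fb<1$ for every exceptional divisor $E\subset X'$.

\begin{theo}\label{thm3}
If $(X,B)$ is a projective klt pair, there are projective birational morphisms $X_m\to\dots\to X_1\to X$ such that $X_1\to X$ is a small $\mathbb Q$-factorialization, each $X_{j+1}\to X_j$ is a step, and $X_m$ is smooth.
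\end{theo}

For smooth $X$, Shen \cite{Shen} and Datar \cite{Datar} gave K\"ahler approximations with a uniform Ricci lower bound for normal crossing divisors, and Guo, Song and Sturm \cite{GSS1} did so for much more general currents. For singular $X$, recent work has concentrated on the synthetic RCD condition \cite{Sz,GS,CCHSTT} (see also \cite{dBS}). The strongest result we know is that of Guo, Song and Sturm \cite{GSS2}: singular K\"ahler-Einstein metrics on compact klt spaces define RCD spaces homeomorphic to $X$. This does not provide smooth approximations with a Ricci lower bound. In the other direction, Proposition \ref{weighted} and the stability of the RCD condition show that $\hat X$ is $\mathrm{RCD}(\lambda,2n)$.

The conclusion of \cite{CDS} has to be changed in this generality. If K\"ahler metrics on $Y$ satisfy $[\omega_i]\to[\omega]$ and $\Ric(\omega_i)\geq(\lambda-o(1))\omega_i$, then $2\pi c_1(Y)-\lambda[\omega]$ is nef. This fails for $Y=X$ when $B$ is not nef, and it fails on every resolution of a surface with a point of type $\frac13(1,1)$. We do not know whether the factor $S^2$ can be removed using Riemannian metrics, or whether the error $1/i$ can be removed when $\lambda=0$.

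The use of a small sphere to make room for blow-ups is due to Hupp, Naber and Wang \cite{HNW}, who blew up points of smooth four-manifolds. Our passage from Theorem \ref{thm2} to Theorem \ref{thm1} follows the conformal change of Sturm \cite{Sturm} and Carron, Mondello and Tewodrose \cite{CMT}, and the warped products of Lott \cite{Lott}. For Theorem \ref{thm2} we change the volume form slowly, once for each step. The cut-off functions must be adapted to the unknown metric, and we find them by a fixed point argument. Theorem \ref{thm3} uses the interpolated thresholds that McKernan proposed as a tool for resolving foliations, and their ascending chain condition, proved by Cascini, Liu, Spicer and Svaldi \cite{CLSS}.

We write $\ddc=\sqrt{-1}\partial\bar\partial$. The Riemannian Laplacian of a K\"ahler metric $\omega$ is $\Delta=2\tr_\omega\ddc$.

\begin{defi}\label{def}
Let $X$ be projective, with $(X,B)$ klt for some $B$. A singular K\"ahler metric with $\Ric\geq\lambda$ is a positive current $\omega=\theta+\ddc\varphi$, with $\theta$ a smooth K\"ahler form on $X$ and $\varphi$ bounded, such that
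\begin{enumerate}
\item $\omega$ is a smooth K\"ahler metric on a dense Zariski open set $U\subset X_{reg}$;
\item on a resolution, $\omega^n$ has $L^p$ density for some $p>1$;
\item $\Ric(\omega)\geq\lambda\omega$ as currents on $X_{reg}$.
\end{enumerate}
\end{defi}

The completion $\hat X$ of $(U,\omega)$ is unchanged when $U$ is replaced by a smaller dense Zariski open set.

\section{Proof of Theorem \ref{thm3}}

By \cite[Corollary 1.4.3]{BCHM} we may assume that $X$ is $\mathbb Q$-factorial and klt. By the same result, if $(X,\fb^c)$ is klt then any finite set of exceptional divisors over $X$ of log discrepancy less than $1$ is the set of exceptional divisors of a step. A projective birational morphism to a $\mathbb Q$-factorial variety carries an effective, exceptional, relatively anti-ample divisor. So its exceptional locus is the union of its exceptional divisors.

We will repeatedly replace $X$ by the result of a step, with three aims:
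\begin{enumerate}
\item to obtain a generically finite morphism $X\to(\mathbb P^1)^n$;
\item to use the resulting flag of foliations to split a logarithmic tangent sheaf of $X$ locally into sheaves of rank one;
\item to deduce that $X$ has abelian quotient singularities, and to resolve these.
\end{enumerate}

\begin{lem}\label{threshold}
Let $\tau$ be a real function on the prime divisors over $X$ which is somewhere positive. Suppose that there is a resolution with simple normal crossing exceptional divisor $\sum E_i$ such that
\begin{equation}\label{tau}
\tau(E)\leq\ord_E\Big(\sum\tau(E_i)E_i\Big)\qquad\text{for all }E.
\end{equation}
Then $s=\inf\{A_X(E)/\tau(E):\tau(E)>0\}$ is attained by some $E_i$. Let $I$ be the set of such $i$, and let $X'\to X$ be a step extracting exactly these divisors. Then $\tau'(E)=\tau(E)-\ord_E\sum_{i\in I}\tau(E_i)E_i$, where the sum is a divisor on $X'$, satisfies $A_{X'}(E)>s\tau'(E)$ for all $E$.
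\end{lem}

\begin{proof}
We have $A_X(E)\geq\ord_E\sum A_X(E_i)E_i$, strictly if the centre of $E$ lies in no $E_i$. So $s$ is attained by some $E_i$, and $A_X(E)=s\tau(E)$ forces the centre of $E$ to lie in an $E_i$ with $i\in I$. In that case its centre on $X'$ lies in the exceptional locus. Now use
\[
A_{X'}(E)-s\tau'(E)=A_X(E)-s\tau(E)+\ord_E\sum_{i\in I}E_i.\qedhere
\]
\end{proof}

For the first aim, let $x$ be a non-constant rational function with divisors of zeros and poles $M_0,M_\infty$, and put $\tau(E)=\min(\ord_EM_0,\ord_EM_\infty)$. This is $\frac1r\ord_E\fb$ for an ideal $\fb$, and it vanishes identically exactly when $x$ is a morphism. Otherwise Lemma \ref{threshold} applies. The step exists because $(X,\fb^{s'/r})$ is klt for $s'<s$, and $\tau'$ is the function defined by $x$ on $X'$. Thus $s$ increases strictly.

A klt variety has quotient singularities in codimension two. Blowing up a component of $M_0\cap M_\infty$ in a smooth orbifold chart shows that $s\leq2$. So $s/2$ is the log canonical threshold of the sum of two general members of the pencil. Thresholds of reduced divisors in a fixed dimension satisfy the ascending chain condition \cite{HMX}, and the process stops. We may therefore assume that a transcendence basis $x_1,\dots,x_n$ defines a morphism to $(\mathbb P^1)^n$.

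\medskip

For the second aim we need some notation. A \emph{local cover} is a normal finite cover $\tilde X$ of an affine open subset of $X$, \'etale in codimension one. It is klt. A vector field is \emph{logarithmic along} a divisor $E$ over $X$ if it is regular and tangent to $E$ at the generic point of $E$.

Let $f:X\to Z$ be a surjective morphism of projective varieties with general fibres of dimension $k$, let $\F=\ker df$, and let $D$ be a reduced divisor. Denote by $T=T(X,D)$ the reflexive sheaf of vector fields in $\F$ tangent to $D$. Its sections are automatically tangent to vertical divisors, so vertical components of $D$ play no role. The fields in $\F$ which are logarithmic along $E$ form a lattice $\Lambda_E$. The order of $\xi_1\wedge\dots\wedge\xi_k$ with respect to $\det\Lambda_E$ is
\begin{equation}\label{order}
\min\{\ord_E\det(\xi_ah_b/h_b):\ h_1,\dots,h_k\in\mathbb C(X)^*\}.
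\end{equation}
Let $\tau(E)\in\mathbb Q$ be the order of a local generator of the $\mathbb Q$-line bundle $\det T$. Then $-\tau$ is the log discrepancy of $\F$ with boundary the horizontal part of $D$, and this foliated pair is log canonical when $\tau\leq0$. On a local cover, $\tau$ is multiplied by the ramification index. For horizontal $E$ we have $\tau(E)=-A_{X,D}(E)$.

\begin{lem}\label{lift}
If $(\tilde X,\fc^c)$ is klt and a vector field $\xi$ preserves $\fc$, then $\xi$ is logarithmic along every divisor of log discrepancy less than $1$.
\end{lem}

\begin{proof}
The field lifts to the normalized blow-up of $\fc$, and then to a functorial log resolution \cite[Corollary 4.7]{GKK}. There it is tangent to the normal crossing divisor $\Sigma$ formed by the exceptional divisors and the zeros of $\fc$. A divisor as in the statement has log discrepancy less than $1$, hence $0$, with respect to $\Sigma$. So it is obtained by blowing up strata, and logarithmic fields lift under such blow-ups.
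\end{proof}

\begin{prop}\label{makelc}
Suppose that $(X,D)$ is log canonical over the generic point of $Z$. After finitely many steps, which extract only vertical divisors and replace $D$ by its strict transform, we have $\tau\leq0$. In each step, every section of $T$ on a local cover is logarithmic along the divisors lying over the extracted ones.
\end{prop}

\begin{proof}
We may assume that $D$ is horizontal and $f$ has connected fibres. By \cite{ADK}, $f$ has a toroidal model $f^\sharp:(X^\sharp,\Sigma)\to(Z^\sharp,\Sigma_Z)$ between log smooth projective pairs, where $\Sigma$ contains $D$ and the exceptional divisors $E_i$ of $X^\sharp\to X$. Let $G$ be the vertical part of $\Sigma$, and let $D^\sharp$ be the sum of $D$ and the horizontal $E_i$. Then $T(X^\sharp,\Sigma)$ is a subbundle of $T_{X^\sharp}(-\log\Sigma)$, and
\begin{equation}\label{KF}
K_{\F^\sharp}=K_{X^\sharp}+G-f^{\sharp*}(K_{Z^\sharp}+\Sigma_Z).
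\end{equation}
Logarithmic forms pull back to logarithmic forms, so $(\F^\sharp,D^\sharp)$ is log canonical. This gives (\ref{tau}). The same argument gives (\ref{tau}) for orders along a coordinate hyperplane of a polydisc, mapped to $X^\sharp$ by any generically \'etale holomorphic map.

Suppose that $\tau$ is somewhere positive, and let $s$ be as in Lemma \ref{threshold}. We claim that for $0<s'<s$ there are an ideal $\fb$ and $j>0$ such that
\begin{equation}\label{ideal}
(X,\fb^{s'/j})\text{ is klt},\qquad\ord_E\fb\geq j\tau(E)\quad\text{for all }E.
\end{equation}
For small rational $\e>0$ the pair $(X^\sharp,(1-\e)D^\sharp+G-\e f^{\sharp*}\Sigma_Z)$ is klt. Let $W$ be a minimal model of it over $X\times Z^\sharp$ \cite{BCHM}, with morphism $p:W\to X$, and let $D_W,G_W$ be the transforms of $D^\sharp,G$. By (\ref{KF}) and the negativity lemma, both $(W,(1-\e)D_W+G_W)$ and $(\F_W,(1-\e)D_W)$ are log canonical.

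For a log canonical algebraically integrable foliated pair, the negative extremal rays are spanned by curves tangent to the foliation \cite[Theorem 3.9]{ACSS}. Such curves are contracted over $Z^\sharp$. Hence $K_{\F_W}+(1-\e)D_W$, being nef over $X\times Z^\sharp$, is nef over $X$. Put
\[
R=p^*(K_\F+D)-K_{\F_W}-(1-\e)D_W=\sum_{E_i\subset W}\tau(E_i)E_i+\e D_W.
\]
Then $-R$ is $p$-nef, $R\geq0$ by the negativity lemma, and $\ord_ER\geq\tau(E)$ for all $E$ by log canonicity. Also $p^*K_X+s'R=K_W+\Gamma$, where
\[
\Gamma=\sum_{E_i\subset W}\big(1-A_X(E_i)+s'\tau(E_i)\big)E_i+s'\e D_W.
\]
If $\e$ was chosen small, then $\Gamma\leq(1-\e')((1-\e)D_W+G_W)$ for some $\e'>0$. So $(W,\Gamma)$ is sub-klt. Add to $R$ a small effective $p$-anti-ample divisor and take $\fb=p_*\cO_W(-jR)$ with $j$ large and divisible. This proves (\ref{ideal}).

A divisor $E_i$ attaining $s$ is vertical, and its log discrepancy for $(X,\fb^{s'/j})$ is at most $(s-s')\tau(E_i)$. Taking $s'$ close to $s$, we see that the step in Lemma \ref{threshold} exists. The function $\tau'$ is the one defined by $T(X',D')$, so $s$ increases strictly.

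To see that the process stops, take $rD$ Cartier with local equation $g$. Let $\mathcal H$ be the foliation on $P=\mathbb P(\cO\oplus\cO(rD))$ with first integrals $f$ and $zg$, where $z$ is the fibre coordinate. It is generated by the fields $\xi-(\xi g/g)z\partial_z$ with $\xi\in T$, so its tangent sheaf is the pull-back of $T$. By (\ref{order}), restricting a valuation from $P$ to $X$ does not decrease $\tau$, and it does not increase the log discrepancy. Both are preserved for the divisors $E\times\mathbb P^1$. Hence
\[
\frac s{1+s}=\sup\{t:\ (1-t)A_P-t\tau_{\mathcal H}\geq0\}.
\]
This is the interpolated log canonical threshold of $(P,\mathcal H)$. For $\mathbb Q$-Gorenstein algebraically integrable foliations on $\mathbb Q$-Gorenstein varieties of fixed dimension, these numbers satisfy the ascending chain condition \cite[Theorem D]{CLSS}.

Finally let $\xi$ be a section of $T$ on a local cover $\tilde X$, and let $\tilde E$ lie over an extracted divisor. Choose $s'$ with $(s-s')\tau(\tilde E)<1$, and $\fb$ as in (\ref{ideal}). Map a polydisc around a general point of $\tilde E$ to $\tilde X$ and compose with the local flow $\Phi_t$ of $\xi$. The flow preserves $T$, so the pull-back of $\det T$ still has order $\tau(\tilde E)$ along $\tilde E$. Near a general point of $\tilde E$ the composite lifts to $X^\sharp$. Thus (\ref{tau}) and (\ref{ideal}) give $\ord_{\tilde E}(h\circ\Phi_t)\geq j\tau(\tilde E)$ for $h\in\fb$. Expanding in $t$, the ideal $\fc$ generated by all $\xi^ah$, with $a\geq0$ and $h\in\fb$, has order at least $j\tau(\tilde E)$. It contains $\fb$ and is preserved by $\xi$, so Lemma \ref{lift} applies to $\fc^{s'/j}$.
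\end{proof}

Write $T_k$ and $\tau_k$ for the objects defined by $f_k=(x_{k+1},\dots,x_n)$. Thus $T_0=0$, $T_k\subset T_{k+1}$ and $T_n=T_X(-\log D)$.

\begin{prop}\label{split}
For each $k\leq n$, after finitely many steps there is a reduced divisor $D$ such that
\begin{center}
$(H_k)$\qquad $\tau_k\leq0$, and $T_k$ is locally a direct sum of sheaves of rank one.
\end{center}
\end{prop}

\begin{proof}
We begin with an observation. Under $(H_k)$ the summands of $T_k$ have generators $\xi_1,\dots,\xi_k$ on a local cover. If these are logarithmic along $\tilde E$, then they form a basis of $\Lambda_{\tilde E}$, because $\tau_k\leq0$. So $(H_k)$ survives any step along whose exceptional divisors these fields are logarithmic, provided we add the horizontal exceptional divisors to $D$.

The case $k=0$ is trivial. Assume $(H_k)$ and discard the $f_k$-vertical components of $D$. Let $X_\eta$ be the generic fibre of $f_{k+1}$, with its map $x_{k+1}:X_\eta\to\mathbb P^1_\eta$. Choose a finite set $S$ of closed points of $\mathbb P^1_\eta$ including those with non-reduced fibres, and add to $D$ the closures of the reduced fibres over $S$. This leaves $T_k$ unchanged. On $X_\eta$, a local generator of $\Omega^1_{\mathbb P^1}(\log S)$ gives a map $T_{k+1}\to\cO$ with kernel $T_k$, which is onto in codimension one. This form is logarithmic along every divisor over $X_\eta$, so $\tau_{k+1}\leq\tau_k\leq0$ for such divisors. In other words $(X_\eta,D_\eta)$ is log canonical.

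Call a subvariety $W$ of codimension two \emph{bad} if $T_k$ is not a subbundle of $T_{k+1}$ in a smooth orbifold chart at a general point of $W$. There are finitely many of these. None is $f_k$-horizontal. Indeed, in that case $(H_k)$ makes $D$ a normal crossing divisor in the chart, and by generic smoothness $T_k$ is a subbundle of $T_n$. Enlarging $S$, we arrange that every bad $W$ meeting $X_\eta$ lies over $S$.

Now apply Proposition \ref{makelc} to $f_{k+1}$. This gives $\tau_{k+1}\leq0$, keeps $(H_k)$, and does not change $X_\eta$. Every bad $W$ then lies in an $f_k$-vertical prime divisor $P$ to which $T_{k+1}$ is tangent: we take either a component of $D$ over $S$ or an $f_{k+1}$-vertical divisor. We show that this is impossible.

Work in the chart near a general point $w\in W$, and let $I$ be the ideal of $W$. Both sheaves are free there, and $T_k$ has a basis $\xi=\xi_1,\xi_2,\dots,\xi_k$ with $\xi\in I\,T_{k+1}$. The flows of the $\xi_a$ preserve $T_{k+1}/T_k$, so these fields are tangent to $W$. If $\xi(I)\subset I^2$, the blow-up of $W$ has $\tau_k\geq1$, contrary to $(H_k)$. So some section of $T_{k+1}$ is not tangent to $W$. Since $T_{k+1}$ preserves the singular locus of $D\cup P$, this divisor is smooth at $w$ and equals $P$ there. In coordinates with $P=\{y=0\}$ and $I=(x,y)$ we have
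\[
\xi_ay\in(y),\qquad\xi y\in yI,\qquad\xi x\equiv ax+by\mod I^2.
\]
If $a$ vanishes on $W$, the blow-up with weights $(1,2)$ in $(x,y)$ has $\tau_k\geq1$. So $a(w)\neq0$, and this is the only non-zero eigenvalue of $\xi$ at $w$. The semisimple part of $\xi$ is then $a(w)z\partial_z$ in suitable formal coordinates. Modulo each power of the maximal ideal it is a polynomial in $\xi$ without constant term. Hence $z$ vanishes on $W$ and $\partial_z$ kills $f_k$. The second fact puts $\partial_z$ in the completion of $T_k$, so $\partial_z$ is tangent to $W$. This contradicts the first.

Thus there are no bad subvarieties. Compose index one covers to get a local cover $\tilde X$, with abelian Galois group, on which $(T_{k+1}/T_k)^{**}$ and the summands of $T_k$ are trivial. Taking traces from the smooth charts, we see that
\[
0\to\cO^k\to T_{k+1}\to\cO\to0
\]
is exact on $\tilde X$ outside a closed set of codimension at least three. As $\tilde X$ is affine and Cohen-Macaulay, $H^1(\cO)$ vanishes on the complement of this set. So the sequence splits there, and by reflexivity on all of $\tilde X$. Averaging the splitting over the Galois group gives $(H_{k+1})$.
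\end{proof}

It remains to reach the third aim. Under $(H_n)$ the pair $(X,D)$ is log canonical. A $\mathbb Q$-factorial dlt modification is a step, as we see from the klt pair $(X,(1-\e)D)$. By Lemma \ref{lift} and the observation above it preserves $(H_n)$. So assume that $(X,D)$ is dlt, and let $\tilde X$ be an abelian local cover on which $T_n$ is free.

We use a familiar argument from work on the Lipman-Zariski problem. A component of the singular locus of $\tilde X$ is preserved by all vector fields. These are therefore logarithmic along a divisor $E$ of its normalized blow-up which dominates it. Hence $A_{\tilde X,\tilde D}(E)=-\tau_n(E)\leq0$, and the component maps onto a log canonical centre of $(X,D)$. But $X$ is smooth at the generic point of such a centre, and the cover is \'etale there by purity. So $\tilde X$ is smooth.

Thus $X$ is the coarse space of a smooth Deligne-Mumford stack with abelian stabilizers. By Bergh's theorem \cite{Bergh}, finitely many blow-ups in smooth centres and root constructions along smooth divisors make the coarse space smooth. Root constructions leave the coarse space unchanged. Consider the blow-up of a smooth stack $\mathcal X$ along a smooth connected centre of codimension $d\geq2$ with ideal $I$. The pair $(\mathcal X,I^{d-1/2})$ is klt, and the exceptional divisor has log discrepancy $1/2$. Up to integral closure, a power of $I$ is pulled back from the coarse space. Together with the branch divisor, which is $\mathbb Q$-Cartier, it defines a klt pair there which exhibits the map of coarse spaces as a step. This proves Theorem \ref{thm3}.

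\section{Proof of Theorem \ref{thm2}}

In this section the given metric is $\omega_\infty=\theta_0+\ddc\varphi_\infty$, scaled so that $\lambda\geq-1$. We take $Y=X_m$ from Theorem \ref{thm3}, pull everything back to $Y$, and shrink $U$ so that $Y\to X$ is an isomorphism over it. Fix a small $\gamma>0$ and a compact set $K\subset U$. Constants $C,c$ depend only on $\omega_\infty$ and the background data. They are independent of $\gamma$, $K$ and the parameters introduced below. There are three tasks:
\begin{enumerate}
\item to write down smooth volume forms, depending on cut-off functions, and compute their Ricci forms;
\item given a metric, to construct cut-off functions whose error terms are small for that metric;
\item to arrange that this is the metric with the volume form they define.
\end{enumerate}

For $j\geq1$ let $\theta_j$ be a Fubini-Study form on $X_j$, and let $\Omega_j$ be the volume form given by a smooth Hermitian metric on $K_{X_j}$. For $1\leq j<m$ let $E_j$ be an effective divisor on $Y$, supported on the whole exceptional locus of $Y\to X_j$, with $-E_j$ ample over $X_j$. Let $s_j$ be its defining section, with a smooth norm.

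Let $\fb_j,c_j$ be the data of the step $X_{j+1}\to X_j$. We enlarge $\fb_j$ to the ideal of all functions vanishing to at least the same orders along the exceptional divisors. It is then trivial where the step is an isomorphism. Put $\psi_j=c_j\log\sum|g_a|^2\leq0$, where the $g_a$ generate an ample twist of $\fb_j$. This function is smooth off $E_j$. Similarly choose $\Psi=-\log\sum|g_a|^2\geq1$ using sections on $X$ with common zero set $X\setminus U$, so that $\ddc\Psi\leq C\theta_0$. Define
\[
\Omega_0^+=e^{\gamma\Psi-\varphi_\infty}\omega_\infty^n,\qquad\Omega_j^+=e^{-\psi_j}\Omega_j\ \ (1\leq j<m),\qquad\chi_j=\log\frac{\Omega_{j+1}}{\Omega_j^+}\ \ (0\leq j<m).
\]
All the $\Omega_j^+/\Omega_m$ are bounded in $L^p$ for a fixed $p>1$. On $U$ we have
\begin{equation}\label{background}
\Ric(\Omega_0^+)\geq(1+\lambda)\omega_\infty-(1+C\gamma)\theta_0,\qquad\Ric(\Omega_j^+)\geq-C\theta_j,\qquad\pm\Ric(\Omega_j)\leq C\theta_j.
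\end{equation}

The function $\chi_0+\gamma\Psi$ is quasi-plurisubharmonic on $X_1$ outside codimension two, hence bounded above. So $\chi_0$ is smooth on $U$ and tends to $-\infty$ at its complement. For $j\geq1$, the inequality defining a step says that $\chi_j$ has a logarithmic pole along every exceptional divisor of $X_{j+1}\to X_j$. These divisors are $\mathbb Q$-Cartier, so $\chi_j$ tends to $-\infty$ at their union, and it is smooth elsewhere. Rescaling $\Omega_1,\dots,\Omega_m$ in turn, we assume $\chi_j\leq-1$.

Fix a smooth convex function $M$ with $M(t)=0$ for $t\leq-1$ and $M(t)=t$ for $t\geq1$, and set $M_L(t)=M(t+L)-L$. Consider parameters $\e_j\in(0,1]$, $L_j\geq0$, $\sigma_j\in[0,1]$, and smooth functions $\eta_j:Y\to[0,1]$ equal to $1$ near $E_j$. Put
\[
\hat\eta_j=1-\sigma_j(1-\eta_j),\quad\hat\eta_m=0,\quad b_j=1-M'(\chi_j+L_j),\quad\cE_j(\eta)=\ddc(\eta\psi_j)-\eta\,\ddc\psi_j,
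\]
\[
\alpha=\theta_0+\sum_{j=1}^m\e_j\theta_j,\qquad\Omega=\exp\Big(-\sum_{j=0}^{m-1}M_{L_j}(\chi_j)+\sum_{j=1}^{m-1}(1-\hat\eta_j)\psi_j\Big)\Omega_m.
\]
Then $\Omega$ is a smooth volume form on $Y$. By the theorem of Aubin and Yau there is a unique K\"ahler metric
\begin{equation}\label{MA}
\omega=\alpha+\ddc\varphi,\qquad\omega^n=e^\varphi\Omega.
\end{equation}

\begin{lem}\label{ricci}
We have
\begin{equation}\label{density}
e^{\sum\psi_j}\Omega_m\leq\Omega\leq\Omega_0^++\sum_{j=1}^{m-1}e^{L_0+\dots+L_{j-1}}\hat\eta_j\Omega_j^+.
\end{equation}
If $\hat\eta_j\geq b_j$ for $1\leq j<m$, then
\begin{equation}\label{ric}
\Ric(\omega)\geq-\omega-C_1\gamma\theta_0-C_1\sum_{j=1}^m(\hat\eta_j+b_{j-1})\theta_j+\sum_{j=1}^{m-1}\sigma_j\cE_j(\eta_j).
\end{equation}
\end{lem}

\begin{proof}
The lower bound holds because $M_L(\chi_j)\leq0$. We obtain $\Omega$ from $\Omega_0^+$ by multiplying alternately by factors $e^{\chi_j-M_{L_j}(\chi_j)}\leq\min(1,e^{L_j+\chi_j})$ and $e^{-\hat\eta_j\psi_j}\leq\min(e^{-\psi_j},1+\hat\eta_je^{-\psi_j})$. Just before the factor involving $\psi_j$, the product is at most $e^{L_0+\dots+L_{j-1}}\Omega_j$. This gives the upper bound. Convexity of $M$ gives, on $U$,
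\[
\Ric(\Omega)\geq(1-b_0)\Ric(\Omega_0^+)+\sum_{j=1}^{m-1}\big((\hat\eta_j-b_j)\Ric(\Omega_j^+)+\sigma_j\cE_j(\eta_j)\big)+\sum_{j=1}^m(b_{j-1}-\hat\eta_j)\Ric(\Omega_j).
\]
Now use (\ref{background}) and $\Ric(\omega)=-\omega+\alpha+\Ric(\Omega)$.
\end{proof}

All our choices will satisfy
\begin{equation}\label{Lp}
\|\Omega/\Omega_m\|_{L^p}\leq\sum_{j=0}^{m-1}\big(1+\|\Omega_j^+/\Omega_m\|_{L^p}\big)\leq C.
\end{equation}
By (\ref{Lp}) and the lower bound in (\ref{density}), we have $|\varphi|\leq C$ \cite{EGZ,DP}. Under the same conditions, Guo, Phong, Song and Sturm \cite[Theorem 2.1]{GPSS} proved a uniform Sobolev inequality for the metric $g$ of $\omega$: for some $\nu>1$,
\begin{equation}\label{sob}
\|h\|_{L^{2\nu}}^2\leq C\|h\|^2,\qquad\text{where }\|h\|^2=\int_Y(|\nabla h|^2+h^2)\,dV_g.
\end{equation}
For a function or tensor $V$ put
\[
\|V\|_*=\sup_{h\neq0}\|h\|^{-2}\int_Y|V|h^2\,dV_g.
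\]
Then $\|V\|_*\leq C\|V\|_{L^r}$ with $r=\nu/(\nu-1)$. By H\"older's inequality, each of the measures $\omega^n$ and $\Omega_m$ of a set is bounded by $C$ times a fixed positive power of the other.

Let $\theta^\flat$ be the sum of $\theta_0$ and those $\theta_j$ with $\e_j=1$. Given $\Lambda\geq1$, we call a solution of (\ref{MA}) satisfying (\ref{Lp}) \emph{good} if there is a smooth $V\geq0$ with
\begin{equation}\label{good}
\Ric(\omega)\geq-(1+V)\omega-2C_1\theta^\flat,\qquad\|V\|_*\leq\gamma/2,\qquad\|V^2\|_*\leq\Lambda.
\end{equation}

For a function $u$, consider the weighted manifold with metric $\tilde g=e^{2u}g$ and measure $\tm=e^{2u}dV_g$. It has the same Dirichlet energy as $g$, and its Laplacian is $\tilde\Delta=e^{-2u}\Delta$. The formulas for a conformal change show that its Bakry-\'Emery tensor of dimension $2n+q$ is
\begin{equation}\label{BE}
\Ric_{2n+q}=\Ric(g)-(\Delta u)g-\Big(2n-2+\frac{(2n-2)^2}q\Big)du\otimes du.
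\end{equation}

\begin{lem}\label{gauge}
Suppose that $V\geq0$ is smooth and $\|V\|_*\leq\gamma/2$. Let $(1-\Delta-V/\gamma)\phi=1$ and $u=\gamma\log\phi$. Then
\begin{equation}\label{u}
u\geq0,\qquad-\Delta u\geq V-\gamma+\gamma^{-1}|\nabla u|^2,\qquad\int e^{2u/\gamma}dV_g\leq C,\qquad\||\nabla u|^2\|_*\leq C.
\end{equation}
If (\ref{good}) holds, then also
\[
e^{4u}\leq C\Lambda^{1/2},\qquad\tr_\omega\theta_j\leq C(\e_j)e^{2u},\qquad\Ric_{2n+2}\geq-C\tilde g,
\]
and the heat kernel of $(\tilde g,\tm)$ is at most $C$ for $t\geq1$. Here $\e_0=1$, and $C(\e_j)$ depends only on a lower bound for $\e_j$.
\end{lem}

\begin{proof}
The quadratic form of the operator is at least $\frac12\|h\|^2$. So $\phi$ exists, is positive and has $\|\phi\|\leq C$. Since $(1-\Delta)\phi\geq1$ we have $\phi\geq1$. The differential inequality is a direct computation, and testing it with $h^2$ gives the last part of (\ref{u}).

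Assume (\ref{good}). Testing $-\Delta\phi\leq V\phi/\gamma$ with powers of $\phi$ gives $\|\phi^k\|\leq Ck\gamma^{-1}\Lambda^{1/2}\|\phi^k\|_{L^2}$ for $k\geq1$. Moser iteration gives $\phi\leq(C\Lambda^{1/2}/\gamma)^r$. This bounds $e^{4u}=\phi^{4\gamma}$ as stated, since $\gamma$ is small.

The bisectional curvature of $\theta_j$ is bounded above, $\theta^\flat\leq\alpha$, and $\e_j\theta_j\leq\alpha$. So the Chern-Lu inequality and (\ref{u}) give, for $A=C/\e_j$,
\[
\tr_\omega\ddc(\log\tr_\omega\theta_j-2u-A\varphi)\geq\tr_\omega\alpha-2-An.
\]
The maximum principle bounds $e^{-2u}\tr_\omega\theta_j$. In particular $\theta^\flat\leq Ce^{2u}\omega$, and (\ref{BE}) gives the curvature bound. By (\ref{u}) and H\"older's inequality, (\ref{sob}) holds for $\tm$ with a smaller exponent $\nu'>1$. This bounds the heat kernel.
\end{proof}

In particular $\int h^2d\tm\leq C\|h\|^2$. We turn to the second task. The next lemma uses the fact that the image of $E_j$ in $X_j$ has codimension at least two.

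\begin{lem}\label{barrier}
Let $\omega$ be good and $1\leq j<m$. Suppose that $0<\beta\leq c\e_j$ and that $\e_i\leq2\beta$ for $i>j$. There is a smooth function $w\geq\beta^{1/2}$ with
\[
\int w\,d\tm\leq C\beta^{1/2},\qquad w\geq c\beta^{1/4}\ \text{ on }\{\log|s_j|^2\leq-C/\beta\},
\]
such that $H=|\ddc w|/w+|\nabla w|^2/w^2$ satisfies $\|H\|_*\leq C$ and $\|e^{-4u}H^2\|_*\leq C\beta^{-6}$.
\end{lem}

\begin{proof}
We start from an envelope with prescribed poles, as in \cite{RWN}. Let $\Theta$ be the curvature form of $\cO(E_j)$. The class of $\omega-\beta\Theta$ is K\"ahler. Let $Q$ be the largest $(\omega-\beta\Theta)$-plurisubharmonic function below $-\beta\log|s_j|^2$. Since $Q+\varphi$ is $C\theta_m$-plurisubharmonic with integral at most $C$, we have $Q\leq C$. The obstacle can therefore be replaced by a smooth one. By \cite{Tos}, $Q$ is $C^{1,1}$, and its Monge-Amp\`ere measure is $\omega^n$ restricted to the zero set of $\Phi=\beta^{-1}Q+\log|s_j|^2\leq0$. The $(n-1)$st power of a class from $X_j$ has zero intersection with $E_j$. Hence
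\[
\int_{\{\Phi<0\}}\omega^n=\int_Y\alpha^n-\int_Y(\alpha-\beta\Theta)^n\leq C\beta^2.
\]
By (\ref{u}), the function $\mu_0=\beta^{-1}1_{\{\Phi<0\}}$ has $\int\mu_0\,d\tm\leq C\beta^{1/2}$. The function $h_0=\min(-\Phi,1)$ satisfies $(1-\tilde\Delta)h_0\leq C\mu_0$, and it equals $1$ where $\log|s_j|^2\leq-C/\beta$.

Let $P_t$ be the heat semigroup of $\tilde\Delta$. Then $h_0\leq C\int_0^\infty e^{-t}P_t\mu_0\,dt$. We have $P_t\mu_0\leq\beta^{-1}$ for all $t$, and $P_t\mu_0\leq C\beta^{1/2}$ for $t\geq1$. So if $t_0$ is a small fixed multiple of $\beta$ and $\mu=P_{t_0}\mu_0$, then $\int_{t_0}^1P_t\mu\,dt\geq c$ on $\{h_0=1\}$. Let $\kappa\geq0$ be smooth for $t>0$, equal to $t^{1/4}$ on $[0,1]$ and zero for $t\geq2$. Put
\[
w=\beta^{1/2}+\int_0^2\kappa(t)P_t\mu\,dt,\qquad w_1=\int_0^1t^{-3/4}P_t\mu\,dt.
\]
The stated bounds on $w$ follow at once.

In this paragraph and the next, norms, Hessians and integrals refer to $(\tilde g,\tm)$. Integration by parts in $t$ gives $-\tilde\Delta w=\int\kappa'P_t\mu\,dt\geq w_1/4-Cw$. Testing with $h^2/w$ gives
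\begin{equation}\label{hardy}
\int h^2\Big(\frac{w_1}w+\frac{|\nabla w|^2}{w^2}\Big)\leq C\|h\|^2.
\end{equation}
The Bochner formula gives, for any functions $v$ and $\rho$,
\begin{equation}\label{bochner}
\int\rho^2|\Hess v|^2\leq C\int\Big(\rho^2(\tilde\Delta v)^2+(\rho^2+|\nabla\rho|^2)|\nabla v|^2\Big).
\end{equation}

Since $\Ric_{2n+2}\geq-C\tilde g$, the Li-Yau inequality and the Gaussian bounds for the heat kernel and its derivatives hold \cite{BQ,JLZ}. They give a uniform $a>1$ such that, for $t\leq2$, the functions $v=P_t\mu$, $v'=P_{at}\mu$ and $v''=P_{a^2t}\mu$ satisfy
\[
\sqrt t\,|\nabla v|+t|\tilde\Delta v|\leq Cv',\qquad v'+t|\nabla v'|^2/v'\leq Cv''.
\]
Apply (\ref{bochner}) with $\rho=f/\sqrt{v'}$. We get
\[
\int f^2|\Hess v|\leq\int f^2\Big(\frac{t|\Hess v|^2}{v'}+\frac{v'}t\Big)\leq C\int\Big(\frac{f^2}t+|\nabla f|^2\Big)v''.
\]
Integrating against $\kappa\,dt$ gives $\int f^2|\Hess w|\leq C\int(f^2(w_1+w)+|\nabla f|^2w)$. Taking $f=h/\sqrt w$ and using (\ref{hardy}), we find
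\[
\int h^2|\Hess w|/w\leq C\|h\|^2.
\]
Also $|\nabla w|+|\tilde\Delta w|\leq C/\beta$, so (\ref{bochner}) gives $\int h^2|\Hess w|^2\leq C\beta^{-2}\|h\|^2$.

We now return to $g$. For a $2$-tensor $S$ we have $|S|_{\tilde g}\,d\tm=|S|_g\,dV_g$, and the two Hessians of $w$ differ by at most $C|\nabla u||\nabla w|$. Both bounds on $H$ follow from the estimates above, (\ref{u}) and $w\geq\beta^{1/2}$.
\end{proof}

A cut-off made from one such $w$ has an error of bounded size. We make the error small by averaging cut-offs at widely separated depths.

\begin{prop}\label{cutoff}
Fix $1\leq j<m$, $\e>0$ and an integer $N$. Let $\ell$ be large in terms of $\e,N,K$, and put $\cN_j=\{\log|s_j|^2\leq-Ce^{2^N\ell}\}$. Suppose that $\omega$ is good, $\e_j\geq\e$, and $\e_i\leq2e^{-2^N\ell}$ for $i>j$. Then there is a smooth $\eta$ with
\begin{equation}\label{eta}
0\leq\eta\leq1,\qquad\eta=0\text{ on }K,\qquad\eta=1\text{ on }\cN_j,\qquad\int\eta\,\Omega_m\leq e^{-c\ell},
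\end{equation}
\[
\|\cE_j(\eta)\|_*\leq C/N,\qquad\||\cE_j(\eta)|^2\|_*+\sup|\nabla\eta|\leq C'\Lambda^{1/2}.
\]
Here $C'$ depends on $\e,N,K,\ell$ but not on $\Lambda$.
\end{prop}

\begin{proof}
For $1\leq i\leq N$ put $d_i=2^i\ell$, and let $w_i,H_i$ be given by Lemma \ref{barrier} with $\beta_i=e^{-d_i}$. Fix a smooth $\zeta_0:\mathbb R\to[0,1]$ equal to $0$ below $-0.4$ and to $1$ above $-0.3$. Set
\[
f_i=\zeta_0(d_i^{-1}\log w_i),\qquad\bar\eta=\frac1N\sum f_i.
\]
Then $\bar\eta=1$ on $\cN_j$, and $\{\bar\eta>0\}$ has volume at most $Ce^{-\ell/10}$.

Put $\Xi=\ell-\psi_j$ and $J=|\nabla\log\Xi|^2$. For large $\ell$ we have $\Delta\Xi\leq C(\e)e^{2u}\leq\Xi e^{2u}$. Testing with $h^2/\Xi$, after truncating $\Xi$, gives $\|J\|_*\leq C$. Write $y_i=\Xi/d_i$ and $\rho_i^2=\min(y_i,y_i^{-1})$. Then $\sum\rho_i^2\leq C$, $|\nabla\rho_i|^2\leq\rho_i^2J$, and
\[
|\cE_j(f_i)|\leq Cy_i\big(H_i+\sqrt{H_iJ}\big)\leq C(y_i+y_i^3)H_i+C\rho_i^2J.
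\]
The sum over $i$ of the last terms has $\|\cdot\|_*\leq C$.

Since $\int e^{-c\psi_j}\omega^n\leq C$, there is a uniform $A\geq2$ with $\|e^{4u}\Xi^61_{\{y_i>A\}}\|_{L^r}\leq C\beta_i^8$. By the Cauchy-Schwarz inequality,
\[
\|(y_i+y_i^3)H_i1_{\{y_i>A\}}\|_*\leq C\beta_i^4\,\|e^{-4u}H_i^2\|_*^{1/2}\leq C\beta_i.
\]
Where $y_i\leq A$ we have $y_i+y_i^3\leq C\rho_i^2$, and
\[
\sum_i\int H_i(\rho_ih)^2dV_g\leq C\sum_i\|\rho_ih\|^2\leq C\|h\|^2+C\int Jh^2dV_g\leq C\|h\|^2.
\]
None of these constants depends on $N$, so $\|\cE_j(\bar\eta)\|_*\leq C/N$.

Take $\eta=\zeta\bar\eta$, where $\zeta$ is a fixed cut-off function vanishing on $K$ and equal to $1$ near $E_j$. On the support of $d\zeta$ the form $\theta_j$ is K\"ahler and $\psi_j$ is smooth. So the new terms in $\cE_j$ are bounded by $C(\e,K)(\bar\eta e^{2u}+|\nabla\bar\eta|e^u)$. Their norm $\|\cdot\|_*$ is at most $C(\e,K)(e^{-c\ell}+\ell^{-1})$, which is less than $1/N$ for large $\ell$. Finally $|\psi_j|+e^{-u}|\nabla\psi_j|\leq C'$ outside $\cN_j$. The remaining bounds follow from $\|e^{-4u}H_i^2\|_*\leq C'$, $|\nabla w_i|\leq C'e^u$ and $e^{4u}\leq C\Lambda^{1/2}$.
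\end{proof}

For the third task we first fix the parameters. Choose $N$ so that $1/N$ is a sufficiently small uniform multiple of $\gamma$. Then choose
\[
\e_1^*,\ L_0^*,\ \ell_1,\ \e_2^*,\ L_1^*,\ \ell_2,\ \dots,\ \ell_{m-1},\ \e_m^*,\ L_{m-1}^*
\]
in this order, subject to the following conditions. In them $b_j$ is formed with $L_j^*$, $\eta_j$ is any function satisfying (\ref{eta}) with $\ell=\ell_j$, and $\eta_m=0$.
\begin{enumerate}
\item[(a)] $\e_j^*\leq\gamma$, and $\e_j^*\leq e^{-2^N\ell_i}$ for $i<j$.
\item[(b)] $\chi_j+L_j^*\geq1$ on $K$, and also outside $\cN_j$ when $j\geq1$.
\item[(c)] Proposition \ref{cutoff} applies with $\e=\e_j^*$ and $\ell=\ell_j$, and $\|e^{L_0^*+\dots+L_{j-1}^*}\eta_j\Omega_j^+/\Omega_m\|_{L^p}\leq1$.
\item[(d)] $\|(\eta_j+b_{j-1})\tr_\omega\theta_j\|_*\leq1/N$ for every good $\omega$ with $\e_j\geq\e_j^*$.
\end{enumerate}
Condition (d) holds for large $L_{j-1}^*$ and $\ell_j$, because Lemma \ref{gauge} bounds its left side by $C(\e_j^*)(\int(\eta_j+b_{j-1})\Omega_m)^c$. These choices do not depend on $\Lambda$.

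\begin{prop}\label{fixed}
For large $\Lambda$ there are $\eta_j$ satisfying (\ref{eta}) such that the solution of (\ref{MA}) with $\e_j=\e_j^*$, $L_j=L_j^*$ and $\sigma_j=1$ is good. Moreover
\begin{equation}\label{final}
\Ric(\omega)\geq-(1+V)\omega-C_1\gamma\theta_0,
\end{equation}
where $V$ is as in (\ref{good}) and vanishes on any prescribed compact subset of the interior of $K$.
\end{prop}

\begin{proof}
Arrange the parameters in the list
\[
(\e_1,L_0,\sigma_1,\e_2,L_1,\sigma_2,\dots,\sigma_{m-1},\e_m,L_{m-1}).
\]
Start from $\e_j=1$, $L_j=0$, $\sigma_j=0$, and move the entries to their final values one at a time, \emph{from right to left}. This gives a path parametrized by $s\in[0,1]$. Once an entry has moved, all entries to its right are final.

Let $\cK$ be the convex set of smooth tuples $\eta=(\eta_j)$ which satisfy (\ref{eta}) and have Lipschitz constant at most $\Lambda_1$ with respect to $\theta_m$. We give it the supremum metric. It contains some $\eta^0$ if $\Lambda_1$ is large. Each $(s,\eta)\in[0,1]\times\cK$ defines a solution of (\ref{MA}). For each $j$, either $L_0=\dots=L_{j-1}=0$ or $\sigma_j=1$, so (\ref{density}) and (c) give (\ref{Lp}). Also either $\sigma_j=0$ or $L_j=L_j^*$, so $\hat\eta_j\geq b_j$ by (b), and (\ref{ric}) holds.

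Let $\cG$ be the set of $(s,\eta)$ with good solution. By (\ref{ric}) it contains $\{0\}\times\cK$. On $\cG$, Lemma \ref{gauge} and the bound $\Omega\leq e^{\sum L_j^*}\Omega_m$ make $\omega$ uniformly equivalent to $\theta_m$, with a constant independent of $\Lambda_1$. So, given $\Lambda$, we can fix $\Lambda_1$ larger than the Lipschitz constants of all functions which Proposition \ref{cutoff} produces from these metrics.

On $\cG$ the right side of (\ref{MA}) is uniformly Lipschitz, so $\varphi$ is bounded in $C^{2,a}$ for some $a\in(0,1)$ \cite{Wang}. The data of (\ref{MA}) are uniformly continuous functions of $(s,\eta)$ with values in $C^a$. The inverse function theorem then gives $\delta>0$ with the following property. If $(s,\eta)$ is within $\delta$ of a point of $\cG$, the two metrics agree up to a factor $2$. We also take $\delta$ so small that $\sigma_j(s)>0$ and $|s-s'|<\delta$ imply $\e_i(s')\leq2\e_i^*$ for all $i>j$.

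The set $\cG$ is totally bounded. Cover it by finitely many $\delta/2$-balls with centres $p_k\in\cG$, $k\geq1$. If $\e_i\leq2\e_i^*$ at $p_k$ for all $i>j$, let $\eta_j^k$ be given by Proposition \ref{cutoff} for the metric at $p_k$. Otherwise put $\eta_j^k=\eta_j^0$. Choose a continuous partition of unity $\pi_0,\pi_1,\dots$ on $[0,1]\times\cK$, with $\pi_k$ supported within $\delta$ of $p_k$ for $k\geq1$, and with $\pi_0=0$ on the open $\delta/4$-neighbourhood $\mathcal U$ of $\cG$. Then
\[
F(s,\eta)=\sum_{k\geq0}\pi_k(s,\eta)\,\eta^k
\]
maps $[0,1]\times\Pi$ continuously to $\Pi$, where $\Pi\subset\cK$ is the convex hull of the $\eta^k$.

Suppose that $(s,\eta)\in\mathcal U$ and $F(s,\eta)=\eta$. If $\e_j<1$ then $L_{j-1}$ and $\sigma_j$ are final. So (\ref{ric}) gives the first inequality of (\ref{good}) with
\[
V=\sum_j\sigma_j|\cE_j(\eta_j)|+C_1\sum_{\e_j<1}(\eta_j+b_{j-1})\tr_\omega\theta_j.
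\]
The operator $\cE_j$ is linear, and $\omega$ is within a factor $2$ of the metric at $p_k$ whenever $\pi_k>0$. Proposition \ref{cutoff} and (d) therefore give
\[
\|V\|_*\leq C/N<\gamma/2,\qquad\|V^2\|_*\leq C'\Lambda^{1/2},
\]
with $C'$ independent of $\Lambda$ and $\Lambda_1$. Take $\Lambda>C'^2$ and replace $V$ by a close smooth majorant. We conclude that $(s,\eta)\in\cG$.

Thus, within the set $\{F(s,\eta)=\eta\}$, the subset lying in $\cG$ is both open and closed. Browder's theorem \cite{Browder} says that the fixed point set of a continuous family, over $[0,1]$, of self-maps of a finite-dimensional compact convex set has a connected component meeting both ends. This component meets $\cG$ at $s=0$, so it lies in $\cG$. At $s=1$ all $\e_j<1$ for $j\geq1$, so (\ref{ric}) gives (\ref{final}). The function $V$ displayed above then vanishes on $K$, and its majorant can be chosen as stated.
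\end{proof}

To complete the proof of Theorem \ref{thm2}, apply Proposition \ref{fixed} with $\gamma_i\to0$ and compact sets exhausting $U$. This gives metrics $\omega_i$, with $[\omega_i]\to[\omega_\infty]$ by (a). On a fixed compact subset of $U$ we have, for large $i$,
\[
\Omega=\Omega_0^+,\qquad V_i=0,\qquad\Delta\phi_i=\phi_i-1\geq0.
\]
The squared gradient of a fixed cut-off function in $U$ is bounded by a multiple of $\tr_{\omega_i}\theta_0\leq Ce^{2u_i}$, which is bounded in $L^{2r}$. So local Moser iteration with (\ref{sob}) bounds $\phi_i$ locally. It follows that $\omega_i$ is locally uniformly equivalent to $\theta_0$ on $U$. By the Evans-Krylov and Schauder estimates it is bounded in $C^\infty_{loc}(U)$. Any limit of the potentials is a bounded solution of $(\theta_0+\ddc\varphi)^n=e^{\varphi-\varphi_\infty}\omega_\infty^n$, and so equals $\varphi_\infty$ by uniqueness \cite{EGZ}. Hence $\omega_i\to\omega_\infty$ in $C^\infty_{loc}(U)$.

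By (\ref{final}),
\[
(\lambda-k_i)_+\leq V_i+C\gamma_ie^{2u_i}+\min\{(\lambda-k_i)_+,1+\lambda\}.
\]
The last term is bounded and tends to zero locally uniformly on $U$, hence in $L^r$ by (\ref{Lp}). So $\|(\lambda-k_i)_+\|_*\to0$. Passing to a subsequence proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}

We return to the notation $\omega$ for the singular metric, and write $g$ for its Riemannian metric on $U$. We first obtain a pointwise bound on weighted manifolds.

\begin{prop}\label{weighted}
For every $q>0$ there are smooth metrics $\tilde g_i$ and smooth positive measures $\tm_i$ on $Y$ with $\Ric_{2n+q}\geq(\lambda-o(1))\tilde g_i$. They equal $g$ and $dV_g$ on compact sets $K_i$ exhausting $U$, and $\tm_i(Y\setminus K_i)\to0$.
\end{prop}

\begin{proof}
Let $g_i$ be the metrics of Theorem \ref{thm2}, which satisfy (\ref{sob}). Choose smooth $V_i\geq0$, vanishing on compact sets exhausting $U$, with $k_i+V_i\geq\lambda-o(1)$ and $\|V_i\|_*\leq\gamma_i/2\to0$. Let $u_i=\gamma_i\log\phi_i$ be as in (\ref{u}). Then $e^{2u_i}\to1$ in every $L^p$ with $p<\infty$. By elliptic regularity $u_i\to0$ in $C^\infty_{loc}(U)$.

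When $\lambda>0$ we must correct for the stretching by $e^{2u_i}$. Put $a=2n+4n^2/q$ and define
\[
(1-\Delta)z_i=2a\lambda_+(e^{2u_i}-1),\qquad v_i=\frac1{2a}\log(1+z_i).
\]
Then $z_i\geq0$. It tends to zero uniformly by (\ref{sob}), and also in $C^\infty_{loc}(U)$. We have
\[
-\Delta v_i-2a|\nabla v_i|^2=\frac{\lambda_+(e^{2u_i}-1)-z_i/2a}{1+z_i}.
\]
For $f_i=u_i+v_i\geq0$ and $\gamma_i^{-1}\geq2a$, this and (\ref{u}) give
\[
k_i-\Delta f_i-a|\nabla f_i|^2\geq\lambda-o(1)+(1-o(1))\lambda_+(e^{2u_i}-1)\geq(\lambda-o(1))e^{2f_i}.
\]
By (\ref{BE}), the pairs $(e^{2f_i}g_i,e^{2f_i}dV_{g_i})$ satisfy the curvature bound. They converge to $(g,dV_g)$ in $C^\infty_{loc}(U)$, and their total masses converge to the volume of $U$. Since $\Ric(g)\geq\lambda g$, patching them to $(g,dV_g)$ with a fixed cut-off function supported in $U$ costs only $o(1)$ in the curvature bound. A diagonal argument finishes the proof.
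\end{proof}

Take $q=2$, write $\tm_i=F_i^2dV_{\tilde g_i}$, and put
\[
G_i=\tilde g_i+\rho_i^2F_i^2g_{S^2}.
\]
The Ricci tensor of this warped product has no mixed terms. Its horizontal part is $\Ric(\tilde g_i)-2F_i^{-1}\Hess F_i=\Ric_{2n+2}$. Its vertical eigenvalue is $(\rho_iF_i)^{-2}$ plus terms independent of $\rho_i$. Choosing $\rho_i$ small, with $\rho_i\sup F_i\to0$, and passing to a subsequence, we obtain the first two assertions of Theorem \ref{thm1}. The volume of $G_i$ pushes forward to a constant multiple of $\tm_i$.

It remains to identify the limit. For a K\"ahler metric $\omega'$ on $Y$, integration by parts and $\ddc\Psi\leq C\theta_0$ give
\[
\int_{\{\Psi<2T\}}|\nabla\Psi|^2\,\omega'^n\leq CT\int_Y\theta_0\wedge\omega'^{n-1}.
\]
This inequality passes to the limit $\omega$. Cutting off $\Psi$ between $T$ and $2T$, we get functions $\zeta_T\in C_c^\infty(U)$ with values in $[0,1]$, equal to $1$ on $\{\Psi\leq T\}$, such that
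\begin{equation}\label{capacity}
\int_U|\nabla\zeta_T|^2dV_g\leq C/T.
\end{equation}

Let $d$ be the distance of $(U,g)$ and $d_i$ that of $G_i$. We regard $U$ as $U\times\{pt\}\subset Y\times S^2$. For $x,y\in U$ the second assertion gives $\limsup d_i(x,y)\leq d(x,y)$. For the converse, take $R=d(x,y)+1$ and $h=\zeta_T\min(d(x,\cdot),R)$. For large $i$ this function has $|\nabla h|\leq1+R|\nabla\zeta_T|$ with respect to $G_i$. Apply the segment inequality \cite{CC} to $B(x,\delta)\times S^2$ and $B(y,\delta)\times S^2$, with $\delta$ small. It gives a minimizing geodesic between these sets along which the integral of $|\nabla\zeta_T|$ is at most $C(x,y,\delta)\int_U|\nabla\zeta_T|\,dV_g$. Hence
\[
d(x,y)\leq\liminf d_i(x,y)+4\delta+C(x,y,\delta)T^{-1/2}.
\]
Let $T\to\infty$ and then $\delta\to0$. We find that $d_i\to d$ on $U\times U$, and the convergence is uniform on compact sets.

By the Bishop-Gromov inequality, a $\delta$-ball at bounded distance from $x$ has normalized volume bounded below independently of $i$. Since $\tm_i(Y\setminus K_i)\to0$ and $U$ has finite volume, there is a compact set $K\subset U$ such that all these balls meet $K\times S^2$ for large $i$. This proves pointed measured convergence to $\hat X$. The Sobolev inequality (\ref{sob}) bounds the diameters of the $\omega_i$, and $\hat X$ is compact \cite{GPSS}. So the convergence holds without base points, and Theorem \ref{thm1} is proved.

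\medskip

We end with the log canonical case. Here the K\"ahler-Einstein metric was constructed by Berman and Guenancia \cite{BG}. Its completion is in general non-compact; see Fu and Song \cite{FS} for its structure.

\begin{theo}\label{thmlc}
Let $(X,B)$ be a projective log canonical pair with $K_X+B$ ample, and let $\omega$ be its K\"ahler-Einstein metric. Then the conclusions of Theorem \ref{thm1} hold with $\lambda=-1$ and with pointed convergence.
\end{theo}

\begin{proof}
Pull everything back to a $\mathbb Q$-factorial dlt modification $(X',B')$. By \cite{BG}, $\omega=\theta+\ddc\varphi$ is smooth on a dense Zariski open set $U$, and $\omega^n=e^\varphi\mu$ has total mass $\int\theta^n$. Here $\theta$ is semipositive and $\Ric(\mu)=-\theta+2\pi[B']$. Let $s$ be the defining section of the $\mathbb Q$-line bundle $\cO(B')$, with a smooth norm $|s|\leq1$ of curvature $\Theta$. Choose a K\"ahler form $\theta'\geq-\Theta$ on $X'$. For $0<t<1$ the pair $(X',(1-t)B')$ is klt. So by \cite{EGZ,BBEGZ} there is a bounded solution of
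\[
\omega_t^n=e^{\varphi_t}|s|^{2t}\mu,\qquad\omega_t=\theta+t\theta'+\ddc\varphi_t,
\]
which is smooth on $U$. It satisfies Definition \ref{def} on $X'$ with $\lambda=-1$.

By the comparison principle, $\varphi_t\geq\varphi$ and $\varphi_t$ decreases as $t\downarrow0$. The limit $\varphi_0\geq\varphi$ solves the same equation as $\varphi$ on $U$, so $\int e^{\varphi_0}\mu\leq\int\theta^n=\int e^\varphi\mu$. Thus $\varphi_0=\varphi$. The convergence is locally uniform on $U$ by Dini's theorem, and then locally smooth by Savin's small perturbation theorem \cite{Savin}. The total volumes converge as well.

The resolution $Y$ and the open set in Proposition \ref{weighted} can be taken independent of $t$. A further patching and diagonal argument therefore gives Proposition \ref{weighted} for $\omega$. The classes $[\omega_t]$ are bounded, so (\ref{capacity}) also passes to the limit. The construction of $G_i$ and the proof of pointed convergence now apply without change.
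\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} D. Abramovich, J. Denef, K. Karu. \emph{Weak toroidalization over non-closed fields.} Manuscripta Math. 142 (2013).
\bibitem{ACSS} F. Ambro, P. Cascini, V. Shokurov, C. Spicer. \emph{Positivity of the moduli part.} arXiv:2111.00423.
\bibitem{BQ} D. Bakry, Z. Qian. \emph{Harnack inequalities on a manifold with positive or negative Ricci curvature.} Rev. Mat. Iberoamericana 15 (1999).
\bibitem{Bergh} D. Bergh. \emph{Functorial destackification of tame stacks with abelian stabilisers.} Compos. Math. 153 (2017).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi. \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties.} J. Reine Angew. Math. 751 (2019).
\bibitem{BG} R. Berman, H. Guenancia. \emph{K\"ahler-Einstein metrics on stable varieties and log canonical pairs.} Geom. Funct. Anal. 24 (2014).
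\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan. \emph{Existence of minimal models for varieties of log general type.} J. Amer. Math. Soc. 23 (2010).
\bibitem{dBS} M. de Borbon, C. Spotti. \emph{SNC K\"ahler-Einstein metrics and RCD spaces.} arXiv:2601.18741.
\bibitem{Browder} F. Browder. \emph{On continuity of fixed points under deformations of continuous mappings.} Summa Brasil. Math. 4 (1960).
\bibitem{CMT} G. Carron, I. Mondello, D. Tewodrose. \emph{Kato meets Bakry-\'Emery.} arXiv:2305.07428.
\bibitem{CLSS} P. Cascini, J. Liu, C. Spicer, R. Svaldi. \emph{Birational boundedness of stable families.} arXiv:2604.24106.
\bibitem{CC} J. Cheeger, T. Colding. \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products.} Ann. of Math. 144 (1996).
\bibitem{CDS} X-X. Chen, S. Donaldson, S. Sun. \emph{K\"ahler-Einstein metrics on Fano manifolds, I: approximation of metrics with cone singularities.} arXiv:1211.4566.
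\bibitem{CCHSTT} Y. Chen, S-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o, F. Tong. \emph{On K\"ahler-Einstein currents.} arXiv:2502.09825.
\bibitem{Datar} V. Datar. \emph{On convexity of the regular set of conical K\"ahler-Einstein metrics.} Math. Res. Lett. 23 (2016).
\bibitem{DP} J-P. Demailly, N. Pali. \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds.} Internat. J. Math. 21 (2010).
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi. \emph{Singular K\"ahler-Einstein metrics.} J. Amer. Math. Soc. 22 (2009).
\bibitem{FS} X. Fu, J. Song. \emph{Twisted K\"ahler-Einstein metrics and orbifold fundamental groups for log canonical pair.} arXiv:2612.04996.
\bibitem{GKK} D. Greb, S. Kebekus, S. Kov\'acs. \emph{Extension theorems for differential forms and Bogomolov-Sommese vanishing on log canonical varieties.} Compos. Math. 146 (2010).
\bibitem{GPSS} B. Guo, D. H. Phong, J. Song, J. Sturm. \emph{Sobolev inequalities on K\"ahler spaces.} arXiv:2311.00221.
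\bibitem{GS} B. Guo, J. Song. \emph{Nash entropy, Calabi energy and geometric regularization of singular K\"ahler metrics.} arXiv:2502.02041.
\bibitem{GSS1} B. Guo, J. Song, J. Sturm. \emph{Geometric stability for complex Monge-Amp\`ere equations.} arXiv:2609.28978.
\bibitem{GSS2} B. Guo, J. Song, J. Sturm. \emph{Ricci entropy, RCD structures and K\"ahler spaces.} arXiv:2609.28986.
\bibitem{HMX} C. Hacon, J. McKernan, C. Xu. \emph{ACC for log canonical thresholds.} Ann. of Math. 180 (2014).
\bibitem{HNW} E. Hupp, A. Naber, K-H. Wang. \emph{Lower Ricci curvature and nonexistence of manifold structure.} arXiv:2308.03909.
\bibitem{JLZ} R. Jiang, H. Li, H. Zhang. \emph{Heat kernel bounds on metric measure spaces and some applications.} Potential Anal. 44 (2016).
\bibitem{Lott} J. Lott. \emph{Some geometric properties of the Bakry-\'Emery-Ricci tensor.} Comment. Math. Helv. 78 (2003).
\bibitem{RWN} J. Ross, D. Witt Nystr\"om. \emph{Envelopes of positive metrics with prescribed singularities.} Ann. Fac. Sci. Toulouse Math. 26 (2017).
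\bibitem{Savin} O. Savin. \emph{Small perturbation solutions for elliptic equations.} Comm. Partial Differential Equations 32 (2007).
\bibitem{Shen} L. Shen. \emph{Smooth approximation of conic K\"ahler metric with lower Ricci curvature bound.} arXiv:1406.0222.
\bibitem{Sturm} K-T. Sturm. \emph{Ricci tensor for diffusion operators and curvature-dimension inequalities under conformal transformations and time changes.} arXiv:1401.0687.
\bibitem{Sz} G. Sz\'ekelyhidi. \emph{Singular K\"ahler-Einstein metrics and RCD spaces.} arXiv:2408.10747.
\bibitem{Tian} G. Tian. \emph{K-stability and K\"ahler-Einstein metrics.} Comm. Pure Appl. Math. 68 (2015).
\bibitem{Tos} V. Tosatti. \emph{Regularity of envelopes in K\"ahler classes.} Math. Res. Lett. 25 (2018).
\bibitem{Wang} Y. Wang. \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations.} Math. Res. Lett. 19 (2012).

\end{thebibliography}
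\end{document}
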